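\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}

\title{Weyl sums and Waring's problem for very smooth numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Weyl inequality with a power saving for the $k$-th powers of $(\log x)^K$-smooth numbers, for every $k$ and in the optimal range $K>1$. This solves Waring's problem for these numbers, with an asymptotic formula, and gives the power saving in their additive energy predicted by Harper, Matthiesen and Shparlinski. We also characterise the multiplicative monoids of positive integers that are additive bases. The starting point is an integer version of the elimination argument of Edgar--Miller and O'Regan--Shmerkin--Wang.
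\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Introduction}

Smooth numbers are a basic test of how far multiplicative structure forces additive regularity. Let $\cS(x,y)$ be the set of positive integers up to $x$ that are \emph{$y$-smooth}, that is, free of prime factors larger than $y$, and let $\Psi(x,y)=|\cS(x,y)|$. For fixed $K\ge1$ it is classical that
\begin{equation}\label{eq.count}
\Psi\bigl(x,(\log x)^K\bigr)=x^{1-1/K+o(1)}.
\end{equation}
Thus counting leaves room for every large $n$ to be a sum of boundedly many $(\log n)^K$-smooth numbers precisely when $K>1$. The aim of this paper is to make the circle method work in the whole of this range.

Balog and S\'ark\"ozy \cite{BS} wrote every large $n$ as a sum of three $\exp(3\sqrt{\log n\log\log n})$-smooth numbers. Lagarias and Soundararajan \cite{LS} counted $(\log x)^K$-smooth solutions of $a+b=c$ for $K>8$, assuming the Generalised Riemann Hypothesis. Harper \cite{Harper} did so unconditionally for all sufficiently large $K$, and Drappeau and Shao \cite{DS} then obtained the asymptotic formula in Waring's problem, again for sufficiently large $K$. The bilinear estimates in the last two works pay for the sparsity of $\cS(x,y)$. For example, the minor arc bound \cite[Theorem 1]{Harper} saves nothing once $K\le3$.

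For small $K$, even a weak consequence of minor arc cancellation has remained open. Let $E(x,y)$ count the solutions of $n_1+n_2=n_3+n_4$ in $\cS(x,y)$. Harper, Matthiesen and Shparlinski \cite{HMS} have very recently shown that
\[
E(x,y)\lesssim\Psi(x,y)^3\exp(-\delta\log x/\log\log x)
\]
for $c\log x\le y\le(\log x)^K$, with $\delta=\delta(c,K)>0$. They state the expectation that a power of $x$ can be saved when $y=(\log x)^K$, and record that this is known for $K>12$. We prove it for every $K>1$.

Our method comes from geometric measure theory. In their solution of the Erd\H{o}s--Volkmann ring problem, Edgar and Miller \cite{EM} use Marstrand's theorem to make $v_1A+\dots+v_nA$ large, and then remove the coefficients $v_i$ one at a time, using the non-injectivity of $x\mapsto v\cdot x$. O'Regan, Shmerkin and Wang \cite{OSW} made this quantitative by forcing the non-injectivity to occur within a \emph{bounded} sumset of $A$. We carry out their scheme in $\Z$, with long arithmetic progressions in place of sets of positive measure.

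We pass from expansion to cancellation through the Balog--Szemer\'edi--Gowers theorem, as do Bourgain, Glibichuk and Konyagin \cite{BGK}. The resulting multilinear estimate is a relative of those of Bourgain in $\Z/q\Z$ and in $\R$ \cite{B08,B10}, but it concerns a different regime. In those estimates each factor ranges over a set whose size is a fixed power of the modulus or frequency, and the number of factors is large in terms of that power. Here the modulus may far exceed the total number of terms.

\subsection{Main results}

For $\theta\in\R$ and $Y\ge1$ put
\[
\cQ(\theta;Y)=\min_{q\in\N}\bigl(q+Y\|q\theta\|\bigr),
\]
where $\|\cdot\|$ is the distance to the nearest integer. The minor arcs at scale $Y$ are where this quantity is large. For $0<\kappa<1$ and $C\ge1$, call a non-empty set of integers $A\subset[X/C,X]$ an \emph{$(X,\kappa,C)$-set} if
\[
|A\cap d\Z|\le Cd^{-\kappa}|A|\quad\text{for all }d\in\N.
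\]
Taking $d\in A$ shows that $|A|\ge X^\kappa/C^2$. We write $I_L=\{t\in\Z:|t|\le L\}$, and $c\cdot A$ for a dilate. Further notation is in \S\ref{ss.notation}.

Everything else rests on the following counterpart of \cite[Theorem 1.1]{OSW}.

\begin{theorem}\label{thm.expansion}
Let $0<\kappa<1$. There exist $N,M\in\N$ such that the following holds for all large $X$. Let $A_1,\dots,A_N\subset[1,X]$ be sets of at least $X^\kappa$ integers each. Then there are $c_1,\dots,c_M\in A_2\cdots A_N$ and $q\in\N$ with
\[
c_1\cdot(A_1-A_1)+\dots+c_M\cdot(A_1-A_1)\supset q\cdot I_X.
\]
\end{theorem}

From it we deduce a minor arc estimate for products of sparse sets.

\begin{theorem}\label{thm.multi}
Let $0<\kappa,\eta<1$. There exist $m\in\N$ and $\e>0$ such that the following holds for all large $X$. Let $A_1,\dots,A_m$ be $(X,\kappa,X^\e)$-sets and let $f_j:A_j\to\mathbb C$ satisfy $|f_j|\le1$. If $\cQ(\theta;X^m)\ge X^{\eta m}$, then
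\[
\Bigl|\sum_{a_j\in A_j}f_1(a_1)\cdots f_m(a_m)\,e(\theta a_1\cdots a_m)\Bigr|\le X^{-\e}|A_1|\cdots|A_m|.
\]
\end{theorem}

The next three statements are our main results on smooth numbers.

\begin{theorem}\label{thm.weyl}
Let $k\in\N$ and $K>1$. There exists $\tau>0$ such that, for all large $x$, for $y=(\log x)^K$ and for all $\theta\in\R$,
\[
\Bigl|\sum_{n\in\cS(x,y)}e(\theta n^k)\Bigr|\lesssim_{k,K}\Psi(x,y)\,\cQ(\theta;x^k)^{-\tau}.
\]
\end{theorem}

\begin{corollary}\label{cor.energy}
Let $K>1$. There exists $\delta>0$ such that $E(x,y)\le x^{-\delta}\Psi(x,y)^3$ for all large $x$ and $y=(\log x)^K$.
\end{corollary}

\begin{theorem}\label{thm.waring}
Let $k\in\N$, $K>1$ and $\alpha=1-1/K$. There exists $s_0=s_0(k,K)$ such that the following holds for each $s\ge s_0$. Given $n$, put $x=n^{1/k}$ and $y=(\log x)^K$, and let $R(n)$ count the solutions of $n=n_1^k+\dots+n_s^k$ in $\cS(x,y)$. Then, as $n\to\infty$,
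\[
R(n)=\bigl(\mathfrak S(n)+o(1)\bigr)\frac{\Gamma(1+\alpha/k)^s}{\Gamma(s\alpha/k)}\cdot\frac{\Psi(x,y)^s}{n},
\]
where the singular series \eqref{eq.series} satisfies $1\lesssim\mathfrak S(n)\lesssim1$. In particular, every large $n$ is a sum of $s$ $k$-th powers of $(\log n)^K$-smooth numbers.
\end{theorem}

By \eqref{eq.count}, at $K=1$ neither power saving is possible, and no bounded number of summands suffices. On the other hand our $s_0$ is very large, so for large $K$ we do not compete with \cite{Harper,DS} in the number of variables.

Finally, smoothness is not essential. Call $\cM\subset\N$ a \emph{basis} if, for some $h$, every positive integer is a sum of at most $h$ elements of $\cM$.

\begin{theorem}\label{thm.monoid}
Let $\cM\subset\N$ contain $1$ and be closed under multiplication.
\begin{enumerate}
\item[(a)] $\cM$ is a basis if and only if there is $C\in\N$ such that, for every $q$, each residue class modulo $q$ contains a sum of at most $C$ elements of $\cM\cap[1,q^C]$.
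\item[(b)] If $\cM$ is generated by pairwise coprime integers, then it is a basis if and only if $|\cM\cap[1,x]|\ge x^c$ for some $c>0$ and all large $x$.
\end{enumerate}
\end{theorem}

Part (b) determines which sets of primes generate a basis, and with generators $p^k$ it is the Hilbert--Waring theorem. Growth alone does not suffice in general. The monoid $\{2^vu:v\ge0,\ 1\le u\le2^v\}$ has $\gtrsim x^{1/2}$ elements up to $x$, but together with $0$ it is a countable compact subset of $\Z_2$. So are all its sumsets, and none of them can contain the dense set $\N$.

\section{Preliminaries}

\subsection{Notation}\label{ss.notation}

We write $\N=\{1,2,\dots\}$ and $e(t)=e^{2\pi it}$. The notation $f\lesssim g$ means $f=O(g)$. Implied constants, and the meaning of ``large'', may depend on the fixed parameters of the statement being proved.

For sets of integers, $c\cdot A=\{ca:a\in A\}$, while $hA$ is the $h$-fold sumset and $A_1\cdots A_m$ is the product set. The $s$-fold additive convolution of a function $\mu$ on $\Z$ is $\mu^{*s}$.

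We let $[U:V]$ be the least number of translates of $V$ that cover $U$. Clearly
\[
[U:W]\le[U:V][V:W],\qquad[U+U':V+V']\le[U:V][U':V'],
\]
and $[c\cdot U:c\cdot V]\le[U:V]$. A \emph{$\Delta$-approximate group} is a finite symmetric set $H\subset\Z$ with $0\in H$ and $[2H:H]\le\Delta$. It satisfies $[hH:H]\le\Delta^{h-1}$.

If $q$ attains the minimum defining $\cQ(\theta;Y)$ and $a$ is an integer nearest to $q\theta$, then $(a,q)=1$ and $\cQ(\theta;Y)=q(1+Y|\theta-a/q|)$. Dirichlet's theorem and a union bound give, respectively,
\begin{equation}\label{eq.Q}
\cQ(\theta;Y)\le2Y^{1/2},\qquad\operatorname{meas}\{\theta\in[0,1]:\cQ(\theta;Y)\le R\}\le2R^2/Y.
\end{equation}

\subsection{Additive combinatorics}

We use Ruzsa's covering lemma \cite[Lemma 2.14]{TV} in the form $[U:V-V]\le|U+V|/|V|$. We also need the following, see \cite[Lemma 1.4.1]{Tao}.

\begin{proposition}[Balog--Szemer\'edi--Gowers]\label{prop.bsg}
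There is an absolute constant $C_0\ge1$ with the following property. Let $\Delta\ge2$, and let $\nu$ be a finitely supported symmetric probability measure on $\Z$ with $\|\nu*\nu\|_2\ge\|\nu\|_2/\Delta$. Then there are a $\Delta^{C_0}$-approximate group $H$ and $z\in\Z$ with
\[
|H|\le\Delta^{C_0}\|\nu\|_2^{-2},\qquad\nu(z+H)\ge\Delta^{-C_0}.
\]
\end{proposition}

The next lemma is a well-known discrete form of Steinhaus's theorem.

\begin{lemma}\label{lem.steinhaus}
Let $E\subset[1,T]$ be a set of at least $\max(2,\delta T)$ integers, and let $h\ge14/\delta$. Then $h(E-E)\supset q\cdot I_T$ for some $q\in\N$.
\end{lemma}

\begin{proof}
After translating and dividing by a common factor, we may assume that $\min E=0$ and $\gcd E=1$. Then $T'=\max E$ lies in $[\delta T/2,T]$. The image of $F=E-E$ generates $\Z/T'\Z$ and has at least $\delta T'/2$ elements. In the corresponding Cayley graph, the unit balls about every third vertex of a geodesic are disjoint, so the diameter $l$ is at most $6/\delta$. Hence each $t\in I_T$ equals $f+jT'$ with $f\in lF$ and $|j|\le l+2/\delta$. Since $0,\pm T'\in F$, we get $t\in hF$.
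\end{proof}

\subsection{Analytic number theory}

We freely use the divisor bound: $n$ has $n^{o(1)}$ divisors. If $(a,q)=1$, $|\theta-a/q|\le q^{-2}$ and $Z\ge1$, then splitting into blocks of length $q$ gives Vinogradov's classical estimate
\begin{equation}\label{eq.vino}
\sum_{|h|\le Z}\min\bigl(Z,\|h\theta\|^{-1}\bigr)\lesssim(Z/q+1)(Z+q\log2q).
\end{equation}
By \cite[Lemma 13.11]{IK}, for each $T\ge1$ there is a function $g$ with
\begin{equation}\label{eq.separate}
\int_\R|g|\lesssim\log2T,\qquad\int_\R g(t)u^{it}\,dt=\mathbf 1_{u\le T}\quad(u\in\N).
\end{equation}

Now fix $K>1$, and put $y=(\log x)^K$, $\alpha=1-1/K$ and $\Psi=\Psi(x,y)$. By Hildebrand and Tenenbaum \cite[Theorems 2 and 3]{HT}, as $x\to\infty$,
\begin{equation}\label{eq.HT}
\Psi(ct,y)=(c^\alpha+o(1))\Psi(t,y)
\end{equation}
uniformly for $1\le c\le2$ and $x^{1/3}\le t\le x^3$. Iterating this gives
\begin{equation}\label{eq.local}
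\Psi(x/d,y)\lesssim d^{-\alpha/3}\Psi,\qquad\Psi(Dx,y)\lesssim D^{1-1/(2K)}\Psi
\end{equation}
for real $d\ge1$ and $1\le D\le x$. Indeed, for $d\le x^{1/2}$ iteration gives the first bound with exponent $2\alpha/3$, and the range $x^{1/2}<d\le x$ follows by monotonicity.

Lastly, by Granville \cite[Theorem 1]{Gr}, for fixed $q$ and $t>0$ the elements of $\cS(tx,y)$ coprime to $q$ become equidistributed among the reduced residue classes modulo $q$ as $x\to\infty$.

\section{Proof of Theorem \ref{thm.expansion}}

We may assume that $X$ is an integer. Put $\sigma=\kappa/2$ and $n=\lceil4/\sigma\rceil$. The first lemma takes the place of Marstrand's theorem. Its opening step is the renormalisation trick used in \cite[Section 4]{OSW}, with progressions instead of intervals.

\begin{lemma}\label{lem.marstrand}
Let $N\in\N$, and let $A_1,\dots,A_N\subset[1,X]$ be sets of at least $X^\kappa$ integers each. There are $v\in\{1,\dots,X\}^n$ and $h\lesssim_{\kappa,N}1$ such that, for each $j$, the set $B_j=h(A_j-A_j)$ satisfies
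\[
v_1\cdot B_j+\dots+v_n\cdot B_j\supset q_j\cdot I_X\quad\text{for some }q_j\in\N.
\]
\end{lemma}

\begin{proof}
Fix $A=A_j$. Choose an arithmetic progression $P\subset[1,X]$ maximising $|A\cap P|/|P|^\sigma$. Write $P=\{z+dt:1\le t\le Y\}$ and $A'=\{1\le t\le Y:z+dt\in A\}$. By maximality, $|A'|\ge X^\sigma$, and $|A'\cap P'|\le(|P'|/Y)^\sigma|A'|$ for every progression $P'\subset[1,Y]$.

Let $u$ be the difference of two independent uniform points of $(A')^n$. Since $\sigma n\ge4$, for $1\le g\le Y$ and $r\ge1$ we have
\[
\PP(u=0)\le X^{-4},\quad\PP(u\in g\Z^n)\le(2/g)^4,\quad\PP(|u|_\infty\le r)\le(3r/Y)^4.
\]
Summing over $g$, and over dyadic $r$, gives $\E\,\mathbf 1_{u\ne0}\gcd(u)^2\lesssim1$ and $\E\,\mathbf 1_{u\ne0}|u|_\infty^{-2}\lesssim Y^{-2}$. By Cauchy--Schwarz,
\begin{equation}\label{eq.energy}
\E\,\mathbf 1_{u\ne0}\frac{\gcd(u)}{|u|_\infty}\lesssim\frac1Y.
\end{equation}

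For fixed $u\ne0$, we count the $v\in\{1,\dots,X\}^n$ with $v\cdot u=0$. Put $u'=u/\gcd(u)$ and $r=|u'|_\infty\le X$, and say $|u'_n|=r$. Then $v_n$ is determined by the other coordinates, and these satisfy $\sum_{i<n}u'_iv_i\equiv0\pmod r$. As $\gcd(u'_1,\dots,u'_{n-1},r)=1$, this congruence holds on a proportion $1/r$ of $(\Z/r\Z)^{n-1}$. So there are at most $(2X)^{n-1}/r$ such $v$.

With \eqref{eq.energy}, this shows that the average of $\PP(v\cdot u=0)$ over $v$ is $\lesssim1/(XY)$. By Markov's inequality, a single $v$ gives $\PP(v\cdot u=0)\lesssim_N1/(XY)$ for all $N$ sets, each with its own $Y$. By Cauchy--Schwarz, the set $E=v_1\cdot A'+\dots+v_n\cdot A'\subset[1,nXY]$ has $\gtrsim_NXY$ elements. Now apply Lemma \ref{lem.steinhaus} to $E$, and use $d\cdot(A'-A')\subset A-A$.
\end{proof}

Given $v\in\{1,\dots,X\}^n$ and $\Lambda\subset\{1,\dots,n\}$, call a symmetric set $B\ni0$ \emph{$\Lambda$-full} if $\sum_{i\in\Lambda}v_i\cdot B\supset q\cdot I_X$ for some $q\in\N$.

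We now eliminate one coefficient. In \cite{OSW} the necessary collision is produced by comparing volumes in a slab. This is not available to us, since the progression may be a tiny part of the range of the sumset. We use instead a finite form of the observation in \cite{EM} that an injective projection has an additive inverse.

\begin{lemma}\label{lem.eliminate}
Let $|\Lambda|\ge2$ and let $B'$ be $\Lambda$-full. There are $i\in\Lambda$ and $b_l\in3B'$, $l\in\Lambda$, such that for every $\Lambda$-full set $B$, the set $\sum_{l\in\Lambda}b_l\cdot B$ is $(\Lambda\setminus\{i\})$-full.
\end{lemma}

\begin{proof}
Write $\pi(x)=\sum_{l\in\Lambda}v_lx_l$. We first find a non-zero $b\in(3B')^\Lambda$ with $\pi(b)=0$. For some $q'\in\N$ there are $w_t\in(B')^\Lambda$ with $\pi(w_t)=q't$, $1\le t\le X$. If some $w_{t+1}-w_t-w_1$ is non-zero, take it as $b$. Otherwise $w_t=tw_1$ for all $t$, so $c\cdot I_X\subset B'$, where $c$ is a non-zero coordinate of $w_1$. In this case pick distinct $l,l'\in\Lambda$, set $b_l=cv_{l'}$ and $b_{l'}=-cv_l$, and let the other coordinates vanish.

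Choose $i$ with $b_i\ne0$. For every $x\in B^\Lambda$, the relation $\pi(b)=0$ gives
\[
b_i\pi(x)=\sum_{l\in\Lambda\setminus\{i\}}v_l(b_ix_l-b_lx_i).
\]
Each bracket lies in $\sum_{l}b_l\cdot B$. If $\pi(B^\Lambda)\supset q\cdot I_X$, the left side takes every value in $|b_i|q\cdot I_X$.
\end{proof}

For a non-empty set $J$ of indices with least element $j$, a \emph{$J$-sum of length $M$} is a set
\[
c_1\cdot(A_j-A_j)+\dots+c_M\cdot(A_j-A_j),\qquad c_1,\dots,c_M\in\prod_{i\in J\setminus\{j\}}A_i,
\]
where an empty product is $\{1\}$. Suppose that $J,J'$ are disjoint with $\min J<\min J'$, that $B$ is a $J$-sum of length $M$, and that $B'$ is a $J'$-sum of length $M'$. Any $b\in3B'$ is a signed sum of $6M'$ elements of $\prod_{i\in J'}A_i$. Hence $b\cdot B$ lies in a $(J\cup J')$-sum of length $6MM'$.

\begin{proof}[Proof of Theorem \ref{thm.expansion}]
Let $N=(n+1)^{n-1}$ and take $v$ from Lemma \ref{lem.marstrand}. We claim that for each $r=n,n-1,\dots,1$ there are a set $\Lambda$ of size $r$ and $(n+1)^{r-1}$ disjoint sets $J\subset\{1,\dots,N\}$, one of them containing $1$, each admitting a $\Lambda$-full $J$-sum of length $O(1)$. For $r=n$ this is Lemma \ref{lem.marstrand}, with singletons $J$.

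Suppose the claim holds for some $r\ge2$, and put $L=(n+1)^{r-2}$. Order the sets $J$ by their least elements, and apply Lemma \ref{lem.eliminate} to each of the last $nL$ sums in the role of $B'$. At least $L$ of them yield the same index $i$. Pair $L$ of these with the first $L$ sums, which play the role of $B$. By the remark above, each pair gives a $(\Lambda\setminus\{i\})$-full $(J\cup J')$-sum of length $O(1)$. This is the claim for $r-1$.

At $r=1$ we have a $J$-sum $B$ with $1\in J$ and $v_i\cdot B\supset q\cdot I_X$. Then $v_i\mid q$ and $B\supset(q/v_i)\cdot I_X$. Dilating by one element of each $A_j$ with $j\notin J$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm.multi}}

The main step is a mean value estimate, Proposition \ref{prop.mean}. If it fails, then many products $a_1\cdots a_m$ lie in a translate of a small approximate group. To apply Theorem \ref{thm.expansion}, we must turn this into information on \emph{all} products from certain large subsets. The next two lemmas do so by a form of dependent random choice.

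\begin{lemma}\label{lem.core}
Let $m\in\N$ and $0<\gamma<1$. There exists $0<\e<\gamma$ such that the following holds for all large $X$. Let $H$ be an $X^\e$-approximate group and let $1\le Y\le X^{2m}$. Let $A$ be a finite set, $T$ a finite multiset of integers, and $\mathcal R\subset A\times T$ a relation of density at least $X^{-\e}$. Then there are $0\le r\le\gamma/\e$ and $t_1,\dots,t_r\in T$ such that
\begin{align*}
A'&=\{a\in A:(a,t_i)\in\mathcal R\text{ for all }i\le r\},\\
W&=\{u\in I_Y:t_iu\in2H\text{ for all }i\le r\}
\end{align*}
satisfy $|A'|\ge X^{-\gamma}|A|$, and $[t\cdot W:H]\le X^\gamma$ for at least $X^{-\gamma}|T|$ elements $t\in T$.
\end{lemma}

\begin{proof}
Put $r_0=\lceil6m/\gamma\rceil$, $\e=\gamma/(20r_0)$, $\Delta=X^\e$ and $L=X^{\gamma/2}$. Let $A_0$ be the set of $a$ related to at least $|T|/(2\Delta)$ elements of $T$, so that $|A_0|\ge|A|/(2\Delta)$.

We choose the $t_i$ in turn, starting from $r=0$. Given $t_1,\dots,t_r$, define $A'$ and $W$ as in the statement. Call $t$ \emph{stable} if $W_t=\{u\in W:tu\in2H\}$ has at least $|W|/L$ elements. If at least $|T|/(4\Delta)$ elements of $T$ are stable, stop. Otherwise every $a\in A_0\cap A'$ is related to at least $|T|/(4\Delta)$ unstable elements. We may then choose an unstable $t_{r+1}$ related to a proportion at least $1/(4\Delta)$ of $A_0\cap A'$.

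Each step divides $|W|$ by more than $L$. Since $0\in W$ and $L^{r_0}>|I_Y|$, we stop with $r<r_0$. Thus $|A'|\ge(4\Delta)^{-r_0}|A|\ge X^{-\gamma}|A|$.

Cover $4H$ by at most $\Delta^3$ translates of $H$, and $[-2Y,2Y]$ by four intervals of length $Y$. Classify $u\in2W$ by an interval containing $u$ and by translates containing $t_1u,\dots,t_ru$. Two elements of one class differ by an element of $W$, so $|2W|\le4\Delta^{3r}|W|$. For stable $t$, Ruzsa's covering lemma now gives $[W:W_t-W_t]\le4\Delta^{3r}L$. As $t\cdot(W_t-W_t)\subset4H$, we conclude that $[t\cdot W:H]\le4\Delta^{3r_0}L\le X^\gamma$.
\end{proof}

\begin{lemma}\label{lem.box}
Let $m\ge2$ and $0<\gamma<1$. There exists $0<\e_0<\gamma$ such that the following holds for all large $X$. Let $A_1,\dots,A_m\subset[1,X]$ be non-empty sets of integers and let $H$ be an $X^{\e_0}$-approximate group. Suppose that, for some $z$, a proportion at least $X^{-\e_0}$ of the tuples in $A_1\times\dots\times A_m$ have product in $z+H$. Then there are $A_j'\subset A_j$ with $|A'_j|\ge X^{-\gamma}|A_j|$ and
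\begin{equation}\label{eq.box}
[c\cdot(A'_1-A'_1):H]\le X^\gamma\quad\text{for all }c\in A'_2\cdots A'_m.
\end{equation}
\end{lemma}

\begin{proof}
Let $\e_m=\gamma/m$, and let $\e_{j-1}$ be given by Lemma \ref{lem.core} with $\e_j$ in place of $\gamma$. Let $T_j$ be the multiset of products $a_{j+1}\cdots a_m$, with $T_m=\{1\}$, and let $Y_j=(2X)^j$. For $j=1,\dots,m$ we apply Lemma \ref{lem.core} to $A_j,T_j,Y_j$, with parameters $\e_{j-1}<\e_j$, and call the resulting sets $A'_j$ and $W_j$.

For $j=1$ we use the relation $at\in z+H$. Then $A'_1-A'_1\subset W_1$.

For $j\ge2$ we use the relation $[at\cdot W_{j-1}:H]\le X^{\e_{j-1}}$, which has density at least $X^{-\e_{j-1}}$ by the previous step. Let $a\in A'_j$. For each of the chosen $t_1,\dots,t_r$, cover $t_ia\cdot W_{j-1}$ by at most $X^{\e_{j-1}}$ translates of $H$. This splits $a\cdot W_{j-1}$ into at most $X^{r\e_{j-1}}\le X^{\e_j}$ classes. Since $a\cdot W_{j-1}$ has diameter at most $Y_j$, differences within a class lie in $W_j$. Hence $[a\cdot W_{j-1}:W_j]\le X^{\e_j}$.

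The last step also gives $[W_m:H]\le X^{\e_m}$. So for all $a_j\in A'_j$,
\[
[a_2\cdots a_m\cdot W_1:H]\le[W_m:H]\prod_{j=2}^m[a_j\cdot W_{j-1}:W_j]\le X^\gamma.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop.mean}
Let $0<\kappa,\eta<1$. There exist $m,s\in\N$ and $\e>0$ such that the following holds for all large $X$. Let $a_1,\dots,a_m$ be independent uniform elements of $(X,\kappa,X^\e)$-sets $A_1,\dots,A_m$, and let $\mu$ be the law of $a_1\cdots a_m$. Then
\[
\|\mu^{*s}\|_2^2\le X^{-(1-\eta)m}.
\]
\end{proposition}

\begin{proof}
Take $N,M$ from Theorem \ref{thm.expansion} with $\kappa/2$ in place of $\kappa$. Put
\[
m=\lceil4N/\eta\rceil,\qquad M'=3^mM,\qquad\gamma=\kappa\eta/(100M').
\]
Take $\e_0$ from Lemma \ref{lem.box}, and put $\e=\e_0/C_0$, $l=\lceil m/\e\rceil$ and $s=2^{l+1}$. Suppose that the conclusion fails.

Let $\nu_0$ be the convolution of $\mu$ with its reflection, and let $\nu_{i+1}=\nu_i*\nu_i$. The norms $\|\nu_i\|_2\le1$ are non-increasing, and $\|\nu_l\|_2=\|\mu^{*s}\|_2>X^{-m}$ by Plancherel. So $\|\nu_{i+1}\|_2\ge X^{-\e}\|\nu_i\|_2$ for some $i<l$. Proposition \ref{prop.bsg} gives an $X^{\e_0}$-approximate group $H$ with
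\begin{equation}\label{eq.Hsmall}
|H|\le X^{\gamma+(1-\eta)m},
\end{equation}
some translate of which has $\nu_i$-measure at least $X^{-\e_0}$. Since $\nu_i$ is an average of translates of $\mu$, some translate of $H$ has $\mu$-measure at least $X^{-\e_0}$.

Let $A'_j$ be the sets given by Lemma \ref{lem.box}. They are $(X,\kappa,X^{2\gamma})$-sets, so each has at least $X^{\kappa/2}$ elements. From now on, $J$-sums are formed from the $A'_j$. By Theorem \ref{thm.expansion}, some $\{1,\dots,N\}$-sum of length $M$ contains a set $q\cdot I_X$.

Each remaining factor lengthens this progression by almost $X$. Indeed, let $N<j\le m$, and suppose that a $\{1,\dots,j-1\}$-sum $B$ contains $q\cdot I_L$ with $L\ge X$. Fix $a\in A'_j$. By the divisor bound, the proportion of $a'\in A'_j$ with $\gcd(a,a')>X^{\eta/8}$ is at most $X^{2\gamma-\kappa\eta/8+o(1)}<1$. Choose any other $a'$, and write $a=gb$, $a'=gb'$ with $(b,b')=1$. Then $b\ge X^{1-\eta/4}$ and $b,b'\le L$. Each $t\in I_{Lb}$ equals $bu+b'u'$ with $0\le u'<b$ and $|u|\le L+b'$. Hence
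\[
a\cdot B+a\cdot B+a'\cdot B\supset qg\cdot I_{Lb},
\]
and the left side is a $\{1,\dots,j\}$-sum three times as long as $B$.

We arrive at a $\{1,\dots,m\}$-sum $B$ of length at most $M'$ with
\[
|B|\ge X^{(1-\eta/4)(m-N)}\ge X^{(1-\eta/2)m}.
\]
But \eqref{eq.box} gives $[B:H]\le X^{\gamma M'}[M'H:H]\le X^{2\gamma M'}$. With \eqref{eq.Hsmall}, this yields $\eta m/2\le3\gamma M'$, contrary to the choice of $\gamma$.
\end{proof}

The rest is Vinogradov's double application of H\"older's inequality.

\begin{proof}[Proof of Theorem \ref{thm.multi}]
Let $m',s,\e'$ be given by Proposition \ref{prop.mean} with $\eta/4$ in place of $\eta$. Put $m=2m'$, $Y=X^{m'}$ and $\e=\min(\e',\eta/(5s^2))$. Let $\mu_1,\mu_2$ be the laws of the products of the first $m'$ and of the last $m'$ variables. After division by $\prod|A_j|$, our sum is
\[
\Sigma=\sum_u\phi(u)F(u),\qquad F(u)=\sum_v\psi(v)e(\theta uv),
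\]
with $|\phi|\le\mu_1$ and $|\psi|\le\mu_2$. By H\"older's inequality, for some $\phi'$ with $|\phi'|=\mu_1$,
\[
|\Sigma|^s\le\sum_u\phi'(u)F(u)^s=\sum_z\psi^{*s}(z)G(z),\qquad G(z)=\sum_u\phi'(u)e(\theta uz).
\]
A second application gives $|\Sigma|^{s^2}\le\sum_z\mu_2^{*s}(z)|G(z)|^s$. We now use Cauchy--Schwarz, expand $|G|^{2s}$ and sum the geometric series, obtaining
\begin{align*}
|\Sigma|^{2s^2}&\le\|\mu_2^{*s}\|_2^2\sum_{1\le z\le sY}|G(z)|^{2s}\\
&\le\|\mu_1^{*s}\|_2^2\,\|\mu_2^{*s}\|_2^2\sum_{|h|\le sY}\min\bigl(sY,\|h\theta\|^{-1}\bigr).
\end{align*}
Dirichlet's theorem gives coprime $a,q$ with $1\le q\le Y^{2-\eta}$ and $|q\theta-a|\le Y^{\eta-2}$. The hypothesis $\cQ(\theta;Y^2)\ge Y^{2\eta}$ forces $q\ge Y^{2\eta}-Y^\eta\ge Y^\eta$. By \eqref{eq.vino}, the last sum is $\lesssim Y^{2-\eta}\log Y$. So $|\Sigma|^{2s^2}\lesssim Y^{-\eta/2}\log Y$, and $|\Sigma|\le X^{-\e}$.
\end{proof}

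\section{Proof of Theorem \ref{thm.weyl} and Corollary \ref{cor.energy}}

Theorem \ref{thm.multi} applies only deep in the minor arcs. To treat every $\theta$, we apply it to factors whose size is adapted to $\cQ(\theta;x^k)$, much as Harper \cite{Harper} adapts the lengths of his bilinear sums. The next lemma says that, for most cofactors $w$, the point $w\theta$ is minor at the smaller scale.

\begin{lemma}\label{lem.descent}
Let $Q=\cQ(\theta;V)$ be large, with the minimum attained at $q$. Suppose that $\eta>0$, $Y\ge Q^{3/2}$ and $Y^\eta\le Q^{1/5}$. Let $w\le VY^{\eta-1}$ be a positive integer with $\cQ(w\theta;Y)<Y^\eta$. Then
\[
\gcd(q,w)\ge Q^{1/4}\qquad\text{or}\qquad wY\le Q^{-1/4}V.
\]
\end{lemma}

\begin{proof}
Write $\theta=a/q+\beta$ with $(a,q)=1$ and $Q=q(1+V|\beta|)$. There is $1\le r<Y^\eta$ with $\|rw\theta\|<Y^{\eta-1}<1/(2q)$. Also
\[
|rw\beta|\le Y^{2\eta-1}V|\beta|\le Q^{-1/10}/q<1/(2q).
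\]
Hence $\|rwa/q\|<1/q$, so $q\mid rw$ and $|rw\beta|=\|rw\theta\|$. It follows that $\gcd(q,w)\ge qQ^{-1/5}$ and $wY|\beta|\le Q^{1/5}$. If $q\ge Q^{1/2}$ we get the first alternative. Otherwise $V|\beta|\ge Q^{1/2}/2$, and we get the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.weyl}]
Put $\kappa=\alpha/(3k)$ and $\eta=1/10$. Take $m$ and $\e\le\eta$ from Theorem \ref{thm.multi}. We may assume that $Q=\cQ(\theta;x^k)$ is large. Let $q$ attain this minimum, and set
\[
Y=Q^{3/2},\qquad X=Y^{1/m},\qquad Z=X^{1/k},\qquad z=X^{\e/(4km)}.
\]
If $d=\prod p^{l_p}$ divides $n^k$, then $\prod p^{\lceil l_p/k\rceil}\ge d^{1/k}$ divides $n$. So \eqref{eq.local} gives
\begin{equation}\label{eq.div}
|\{n\in\cS(2^mx,y):d\mid n^k\}|\lesssim d^{-\kappa}\Psi\qquad(d\in\N).
\end{equation}

We use the standard factorisation of smooth numbers, as in \cite{FT}. List the prime factors of $n$ that are at most $z$ in increasing order, with multiplicity. Let $a_1$ be the product of the shortest initial run whose product exceeds $Z/z$, and form $a_2,\dots,a_m$ in the same way from what remains. This gives $n=a_1\cdots a_mw$ with $Z/z<a_j\le Z$, unless the list runs out.

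\emph{The list rarely runs out.} Let $\mathcal N$ be the set of $n\in\cS(x,y)$ for which it does. The $z$-smooth part of such an $n$ is at most $Z^m=Y^{1/k}$. If $z\ge y$, then $n\le Y^{1/k}\lesssim x^{3/4}$ by \eqref{eq.Q}, so
\[
|\mathcal N|\lesssim x^{-\alpha/12}\Psi\lesssim Q^{-\kappa/2}\Psi.
\]
If $z<y$, put $D=Y^{4K}$. This is a fixed power of $z$, so $D\le x$, and $\Psi(D,z)\gtrsim D$ by Dickman's theorem. Multiplication maps $\mathcal N\times\cS(D,z)$ into $\cS(Dx,y)$. It is at most $Y$-to-one, because the product and the $z$-smooth part of $n$ determine $n$. By \eqref{eq.local},
\[
|\mathcal N|\lesssim YD^{-1/(2K)}\Psi=\Psi/Y.
\]

\emph{Splitting into boxes.} The \emph{type} of $n=a_1\cdots a_mw$ records, for each $j$, the largest prime factor $p_j$ of $a_j$ and the dyadic interval containing $a_j$. At most $z^{2m}$ types occur in $\cS(x,y)$. Given one of them, put $p_0=2$. Let $A_j$ be the set of integers $a$ in the $j$-th interval that have largest prime factor $p_j$, have no prime factor below $p_{j-1}$, and satisfy $a/p_j\le Z/z<a$.

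If $a_j\in A_j$ and $w$ is $y$-smooth with no prime factor below $p_m$, then our procedure applied to $a_1\cdots a_mw$ returns exactly these factors. Call the set $w\cdot(A_1\cdots A_m)$ a \emph{box} if it meets $[1,x]$. The boxes are disjoint, cover $\cS(x,y)\setminus\mathcal N$, and lie in $\cS(2^mx,y)$. Each is in bijection with $A_1\times\dots\times A_m$.

Discard the types whose boxes have fewer than $z^{-3m}\Psi$ elements in total. This loses at most $z^{-m}\Psi$ integers. For any other type, \eqref{eq.div} shows that the proportion of $a\in A_j$ with $d\mid a^k$ is $\lesssim z^{3m}d^{-\kappa}$. So each $\{a^k:a\in A_j\}$ is an $(X,\kappa,X^\e)$-set.

\emph{Summing over the boxes.} In every box $w^k\le x^kz^{km}/Y\le x^kY^{\eta-1}$. If $\cQ(w^k\theta;Y)<Y^\eta$, then by Lemma \ref{lem.descent} each element $n$ of the box satisfies $\gcd(q,n^k)\ge Q^{1/4}$ or $n^k\le Q^{-1/4}x^k$. By \eqref{eq.local}, \eqref{eq.div} and the divisor bound for $q\le Q$, such boxes contain $\lesssim Q^{-\kappa/5}\Psi$ integers in total.

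For each remaining box $\mathcal B$, we remove the condition $a_1\cdots a_m\le x/w$ by \eqref{eq.separate} with $T=\min(x/w,Y)$. Theorem \ref{thm.multi}, with $f_j(a^k)=a^{it}$ and with $w^k\theta$ in place of $\theta$, then gives
\[
\Bigl|\sum_{n\in\mathcal B,\ n\le x}e(\theta n^k)\Bigr|\lesssim X^{-\e}(\log X)|\mathcal B|.
\]
These bounds add up to $\lesssim X^{-\e}(\log X)\Psi$. Every contribution has now been bounded by $\Psi$ times a fixed negative power of $Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.energy}]
Let $F(\theta)$ be the sum in Theorem \ref{thm.weyl} with $k=1$, so that $E(x,y)=\int_0^1|F|^4$ and $\int_0^1|F|^2=\Psi$. Split the first integral according to whether $\cQ(\theta;x)\le R$. By \eqref{eq.Q} and Theorem \ref{thm.weyl},
\[
E(x,y)\lesssim R^2\Psi^4/x+R^{-2\tau}\Psi^3.
\]
Take $R=x^{1/(4K)}$ and use \eqref{eq.count}.
\end{proof}

\section{Proof of Theorem \ref{thm.waring}}

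Theorem \ref{thm.weyl} loses no factor depending on $x$, so we only need to evaluate the exponential sum near each fixed rational.

Let $\lambda_p$ be the probability measure on $\Z_p$ with density
\begin{equation}\label{eq.density}
\frac{1-p^{-\alpha}}{1-p^{-1}}\,|\xi|_p^{\alpha-1}\ge1-p^{-\alpha}
\end{equation}
with respect to Haar measure, and let $\lambda=\prod_p\lambda_p$ on $\widehat\Z=\prod_p\Z_p$. Fix $q$, $b$ and $0<t\le1$, and put $g=\gcd(b,q)$. Dividing out $g$, and using Granville's theorem, inclusion--exclusion and \eqref{eq.HT}, we find that the proportion of $u\in\cS(x,y)$ with $u\le tx$ and $u\equiv b\pmod q$ tends to
\[
\frac{(t/g)^\alpha}{\varphi(q/g)}\prod_{p\mid q/g}(1-p^{-\alpha})=t^\alpha\lambda(b+q\widehat\Z).
\]
Write $f(\theta)=\Psi^{-1}\sum_{u\in\cS(x,y)}e(\theta u^k)$. It follows that, for fixed $a/q$ and $\beta$,
\begin{equation}\label{eq.limit}
f(a/q+\beta/n)\to G(a/q)\,\omega(\beta)\qquad(n\to\infty),
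\end{equation}
where
\[
G(a/q)=\int e(a\xi^k/q)\,d\lambda(\xi),\qquad\omega(\beta)=\int_0^1\alpha t^{\alpha-1}e(\beta t^k)\,dt.
\]
The singular series is the following sum over reduced fractions in $(0,1]$:
\begin{equation}\label{eq.series}
\mathfrak S(n)=\sum_{a/q}G(a/q)^se(-an/q).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.waring}]
Let $s\ge\max(4k,3/\tau)$. For each $\theta\in\R/\Z$ choose, measurably, a representation $\theta=a/q+\beta/n$ with $a/q\in(0,1]$ reduced and $\cQ(\theta;n)=q(1+|\beta|)$. Let $f_n(a/q,\beta)$ equal $f(\theta)$ at the chosen pairs and $0$ at all others. By orthogonality,
\[
\frac{nR(n)}{\Psi^s}=\sum_{a/q}e(-an/q)\int_\R f_n(a/q,\beta)^se(-\beta)\,d\beta.
\]
Fractions of bounded denominator are separated, so each fixed pair $(a/q,\beta)$ is chosen for all large $n$. Thus $f_n\to G\omega$ pointwise by \eqref{eq.limit}. By Theorem \ref{thm.weyl}, $|f_n|^s$, and hence $|G\omega|^s$, is $\lesssim q^{-3}(1+|\beta|)^{-3}$. Dominated convergence gives $\sum_{a/q}\int|f_n^s-(G\omega)^s|\,d\beta\to0$, so
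\[
\frac{nR(n)}{\Psi^s}=\mathfrak S(n)\int_\R\omega(\beta)^se(-\beta)\,d\beta+o(1).
\]
The function $\omega$ is the Fourier transform of the density $(\alpha/k)u^{\alpha/k-1}$ on $[0,1]$. By Fourier inversion and Dirichlet's integral, the last integral equals $\Gamma(1+\alpha/k)^s/\Gamma(s\alpha/k)$.

Since $|G(a/q)|^s\lesssim q^{-3}$ and $\lambda$ is a product measure, we have $\mathfrak S(n)=\prod_p\sigma_p(n)$, where $\sigma_p(n)=1+O(p^{-2})$ is the part of \eqref{eq.series} with $q$ a power of $p$. By orthogonality,
\[
\sigma_p(n)=\lim_{l\to\infty}p^l\,\lambda_p^{\otimes s}\{\xi_1^k+\dots+\xi_s^k\equiv n\bmod p^l\}.
\]
For $s\ge4k$, this congruence has $\gtrsim_pp^{l(s-1)}$ solutions, uniformly in $n$ and $l$ \cite[Lemmas 2.13 and 2.15]{Va}. So \eqref{eq.density} gives $\sigma_p(n)\gtrsim_p1$. Using this for the finitely many small primes, we conclude that $1\lesssim\mathfrak S(n)\lesssim1$.
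\end{proof}

\section{Proof of Theorem \ref{thm.monoid}}

Both conditions are clearly necessary, and the condition in (a) implies $(1+|\cM\cap[1,q^C]|)^C\ge q$. So in proving sufficiency we may assume that $|\cM\cap[1,x]|\ge x^{2\sigma}$ for all large $x$, where $0<\sigma<1/2$. Put $L=10/\sigma$ and $Z_j=\exp(L^j)$.

We will build a random integer, with factors at each of the scales $Z_j$, that obeys the analogue of Theorem \ref{thm.weyl}.

\begin{lemma}\label{lem.scales}
For all large $j$ there are $d_j\in\N$ and $A_j\subset\N$ with $d_j\cdot A_j\subset\cM\cap[1,Z_j]$ such that, writing $X_j=\max A_j$:
\begin{enumerate}
\item[(i)] $X_j\ge Z_j^{\sigma/2}$ and $A_j\subset[(1-j^{-2})X_j,X_j]$;
\item[(ii)] $|A_j\cap d\Z|\le d^{-\sigma}|A_j|$ for all $d\in\N$;
\item[(iii)] no element of $A_j$ has a prime factor $p\le j^{4/\sigma}$.
\end{enumerate}
If $\cM$ has pairwise coprime generators, we may take $d_j=1$.
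\end{lemma}

\begin{proof}
Classify the elements of $\cM\cap[1,Z_j]$ by intervals of ratio $1-j^{-2}$ and by their valuations at the primes $p\le j^{4/\sigma}$. There are $\exp(j^{O(1)})=Z_j^{o(1)}$ classes, so one class $A$ has at least $Z_j^{3\sigma/2}$ elements.

Choose $d_j\le Z_j$ maximising $d^\sigma|A\cap d\Z|$, and let $A_j=\{a\in\N:d_ja\in A\}$. Maximality gives (ii), and also $|A_j|\ge d_j^{-\sigma}|A|\ge Z_j^{\sigma/2}$, whence (i). A prime $p\le j^{4/\sigma}$ divides all or none of the elements of $A_j$, so (ii) implies (iii).

By (ii), $d_j$ is the greatest common divisor of $d_j\cdot A_j$. With pairwise coprime generators, it is found by taking the least exponent of each generator. Then $A_j\subset\cM$, and we may replace $d_j$ by $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.monoid}]
With $C_1=2L/\sigma$, we have $X_j^5\le X_{j+1}\le X_j^{C_1}$. Take $m,\e$ from Theorem \ref{thm.multi} with $\kappa=\sigma$ and $\eta=1/(10C_1)$, and fix a large $j_0\ge m$. For $J\ge j_0$, let $\xi$ be a product of independent factors, namely $m$ uniform elements of $A_j$ for each $j_0\le j\le J$. Put
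\[
V=V_J=\prod_{j=j_0}^JX_j^m,\qquad D=\prod_{j=j_0}^Jd_j^m\le V^{2/\sigma}.
\]
Then $D\xi\in\cM$, and $V/2\le\xi\le V$ by (i). No implied constant below depends on $J$.

If $d\mid\xi$, then $d$ is a product of divisors of the individual factors. By (iii), a prime $p$ can divide at most $mp^{\sigma/4}$ of the factors, and none of them unless $p^{\sigma/4}>j_0\ge m$. So at most $d^{\sigma/2}$ factorisations of $d$ are possible, and (ii) gives
\begin{equation}\label{eq.xidiv}
\PP(d\mid\xi)\le d^{-\sigma/2}.
\end{equation}

We claim that, for some $\tau>0$,
\begin{equation}\label{eq.xiweyl}
|\E\,e(\theta\xi)|\lesssim\cQ(\theta;V)^{-\tau}.
\end{equation}
Suppose that $Q=\cQ(\theta;V)$ is large. Since $V\le X_J^{5m/4}$, \eqref{eq.Q} gives $Q^{3/2}\le X_J^m$. Let $j$ be least with $Y=X_j^m\ge Q^{3/2}$. Then $j>j_0$, so $Y\le Q^{3C_1/2}$ and $Y^\eta\le Q^{1/5}$. Condition on the product $w$ of the factors from scales other than $j$. As $V/2\le wY\le V$, Lemma \ref{lem.descent} applies and its second alternative is impossible. The first has probability $\lesssim Q^{-\sigma/9}$, by \eqref{eq.xidiv} and the divisor bound. For all other $w$ we have $\cQ(w\theta;Y)\ge Y^\eta$, and Theorem \ref{thm.multi} bounds the conditional expectation by $X_j^{-\e}\le Q^{-\e/m}$. This proves \eqref{eq.xiweyl}.

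Let $s=\lceil2/\tau\rceil$. By \eqref{eq.Q} and \eqref{eq.xiweyl}, $\int_0^1|\E\,e(\theta\xi)|^{2s}\,d\theta\lesssim1/V$. By Cauchy--Schwarz, the set $E\subset[1,sV]$ of values of a sum of $s$ independent copies of $\xi$ has $\gtrsim V$ elements. Moreover $D\cdot E\subset s\cM$.

Next we fill in the scales between the $V_J$. Fix $g\in\cM$ with $g\ge2$. If $g^i\le V$, then $E$ meets $\gtrsim g^i$ residue classes modulo $g^i$, so $|E+g^i\cdot F|\gtrsim g^i|F|$ for every finite set $F$ of integers. Starting from $F=E$ and using this boundedly many times, we obtain the following. Whenever $V\le U\le V^{O(1)}$, there is $F\subset[1,O(U)]$ with $|F|\gtrsim U$ such that each element of $D\cdot F$ is a sum of $O(1)$ elements of $\cM$.

In case (a), let $C$ be as in the hypothesis. In case (b) we have $D=1$, and we put $C=1$. Given a large $x$, take the largest $J$ with $V_J^{1+2C/\sigma}\le x$. Since $V_{J+1}\le V_J^{1+C_1}$, we may take $U=x/D$ above. As $D^C\le x$, each residue class modulo $D$ has a representative that is a sum of at most $C$ elements of $\cM\cap[1,x]$. Adding these representatives to $D\cdot F$ gives $\gtrsim x$ distinct integers in $[1,O(x)]$, each a sum of $O(1)$ elements of $\cM$.

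Thus some sumset of $\cM\cup\{0\}$ has positive lower density. It contains $0$ and $1$, so it is a basis by Schnirelmann's theorem \cite[Chapter 7]{Na}. Hence $\cM$ is a basis.
\end{proof}

\end{document}
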